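\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\NP}{\mathrm{NP}}
\newcommand{\RP}{\mathrm{RP}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Dir}{\mathcal{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\planartutte}{\textup{\textsc{PlanarTutte}}}
\newcommand{\multitutte}{\textup{\textsc{MultiTutte}}}
\newcommand{\prob}[3]{%
\begin{list}{}{\itemsep=-2pt \leftmargin=2em}
\item \textit{Name.} #1
\item \textit{Instance.} #2
\item \textit{Output.} #3
\end{list}}

\begin{document}

\title{Approximating the Tutte polynomial of a planar graph:\\
two intractable half-planes and an algorithm up to $q=4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

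\begin{abstract}
\noindent
Fix rationals $x$ and $y$, and let $q=(x-1)(y-1)$. We ask whether the Tutte
polynomial $T(G;x,y)$ of a planar graph $G$ has a fully polynomial randomised
approximation scheme (FPRAS). Assuming $\RP\neq\NP$, Goldberg and Jerrum ruled
one out in several regions. Their main theorem requires $q\notin[0,5]$. We weaken
this to $q\notin\{1,2\}$, which is best possible. It follows that there is no
FPRAS anywhere in the half-planes $x<-1$ and $y<-1$, except on the two hyperbolas
where exact evaluation is easy. This includes the chromatic polynomial of a planar
graph at every rational $q>2$. In the other direction, we give an FPRAS whenever
$x,y>1$ and $1<q\leq4$. This includes the ferromagnetic three-state Potts model at
every temperature, which is \#BIS-hard on general graphs. The algorithm is based on
the random-cluster Glauber dynamics, whose spectral gap we show to be at least
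$1/(4m^3)$ on every planar graph with $m$ edges. For every $x,y>1$ with $q>4$, the
same dynamics is slow on some planar graphs.
\end{abstract}

\section{Introduction}

\subsection{The Tutte polynomial and its exact evaluation}

Let $G=(V,E)$ be a graph with $n$ vertices and $m$ edges, possibly with loops and
parallel edges. For $A\subseteq E$, write $\kappa(A)$ for the number of components
of $(V,A)$. The Tutte polynomial is
\[
T(G;x,y)=\sum_{A\subseteq E}(x-1)^{\kappa(A)-\kappa(E)}(y-1)^{|A|-n+\kappa(A)}.
\]
Throughout, $q$ stands for $(x-1)(y-1)$, and $H_q$ is the curve on which this
product equals~$q$. Up to simple factors, $T(G;1-q,0)$ is the chromatic polynomial
$P(G;q)$ and $T(G;0,1-q)$ is the flow polynomial. In the quadrant $x,y>1$ we obtain
the partition function of the random-cluster model, which for integer $q$ is that
of the ferromagnetic $q$-state Potts model. Each rational point $(x,y)$ gives a
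computational problem.
\prob{$\planartutte(x,y)$.}{A planar graph $G$.}{$T(G;x,y)$.}
Building on work of Jaeger, Vertigan and Welsh~\cite{JVW}, Vertigan~\cite{Vertigan}
proved that this problem is \#P-hard except on $H_1$ and $H_2$ and at $(1,1)$ and
$(-1,-1)$. In those cases it is solvable in polynomial time.

\subsection{Earlier work on approximation}

An FPRAS is given a graph $G$ and a tolerance $\varepsilon\in(0,1)$. It must run in
time polynomial in $n+m$ and $1/\varepsilon$, and return, with probability at least
$3/4$, a number between $e^{-\varepsilon}T(G;x,y)$ and $e^{\varepsilon}T(G;x,y)$.
In this introduction, all claims that an FPRAS does not exist assume $\RP\neq\NP$.

For general graphs, Goldberg and Jerrum~\cite{GJ08} showed that there is no FPRAS
when $\min(x,y)<-1$ and $q\notin\{0,1,2\}$. Their result for planar graphs is more
restricted. The main theorem of~\cite{GJplanar} says that there is no FPRAS if
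$q\notin[0,5]$ and planar gadgets can shift $(x,y)$ to three points whose second
coordinates satisfy $|y_1|>1$, $|y_2|<1$ and $y_3<0$. A separate argument there
handles the lower branch of~$H_3$.

Kuperberg~\cite{Kuperberg} showed that planar approximation is \#P-hard when
$x,y<0$ and $q>4$. Galanis, Goldberg and Herrera-Poyatos~\cite[Theorem~60]{GGH},
using the method of~\cite{GJsign}, proved \#P-hardness more widely. For
$q\notin\{0,1,2\}$, their result covers the points with $\min(x,y)<-1$ and
$\max(x,y)\notin[0,1]$, as well as parts of the square $[-1,1]^2$. In the two
half-planes this leaves the strips
\begin{equation}\label{eq:strips}
x<-1,\ \ 0\leq y\leq1\qquad\text{and}\qquad y<-1,\ \ 0\leq x\leq1,
\end{equation}
which contain the chromatic and flow polynomials for $q>2$. Bencs, Huijben and
Regts~\cite{BHR} proved hardness for the planar chromatic polynomial at most
non-real $q$, and noted that the real case was open. Recently, Guo and
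Zhang~\cite{GZ} settled the integers $q\geq4$.

On the algorithmic side, consider the quadrant $x,y\geq1$. There is an FPRAS for
all graphs when $q=2$, due to Jerrum and Sinclair~\cite{JS}, and when $q\leq1$, due
to Anari, Liu, Oveis Gharan and Vinzant~\cite{ALOV}. Guo and
Jerrum~\cite{GuoJerrum} showed that the random-cluster Glauber dynamics mixes
rapidly when $q=2$. For $q>2$ the problem on general graphs is
\#BIS-hard~\cite{GJferro}, that is, at least as hard as approximately counting
independent sets in bipartite graphs.

There is now also an FPRAS for counting the common bases of two
matroids~\cite{OpenAI,CL}. It yields one for a range of six-vertex models, which
Platnick and Randall~\cite{PR} use to count $4$-colourings of bipartite planar
graphs. The correspondence of Baxter, Kelland and Wu~\cite{BKW} offers a similar
route to the upper branch of $H_4$ for planar graphs. For $q<4$, however, that
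correspondence produces complex weights.

\subsection{Results for planar graphs}

We prove the following; see Figure~\ref{fig:plane}.
\begin{enumerate}
\item The main theorem of~\cite{GJplanar} holds for every $q\notin\{1,2\}$, and
without the third shift (Theorem~\ref{thm:shift}). Consequently, if
$\min(x,y)<-1$, then $\planartutte(x,y)$ has an FPRAS if and only if
$q\in\{1,2\}$ (Corollary~\ref{cor:half}).
\item If $x,y>1$ and $1<q\leq4$, then the random-cluster Glauber dynamics mixes
rapidly on all planar graphs, and $\planartutte(x,y)$ has an FPRAS
(Theorem~\ref{thm:gap} and Corollary~\ref{cor:fpras}).
\item If $x,y>1$ and $q>4$, then there are planar graphs on which that dynamics
needs superpolynomial time to mix (Theorem~\ref{thm:slow}).
\end{enumerate}
The value $q=4$ is where the phase transition on the square lattice changes from
continuous~\cite{DST} to discontinuous~\cite{DGHMT}. The last two results show that
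it is also the threshold for rapid mixing over all planar graphs, with no
restriction on degrees or temperature.

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=0.62]
\fill[black!12] (-5,-5) rectangle (-1,6);
\fill[black!12] (-5,-5) rectangle (6,-1);
\fill[black!42] (-5,0) rectangle (-1,1);
\fill[black!42] (0,-5) rectangle (1,-1);
\fill[green!15] (1,1) -- (1,6) --
  plot[domain=1.2:6,samples=90] (\x,{1+1/(\x-1)}) -- (6,1) -- cycle;
\fill[green!65!black!55] (1.2,6) --
  plot[domain=1.2:6,samples=90] (\x,{1+1/(\x-1)}) --
  plot[domain=6:1.8,samples=90] (\x,{1+4/(\x-1)}) -- cycle;
\draw[->] (-5,0) -- (6.4,0) node[right] {$x$};
\draw[->] (0,-5) -- (0,6.4) node[above] {$y$};
\draw[dashed] plot[domain=1.2:6,samples=90] (\x,{1+1/(\x-1)});
\draw[dashed] plot[domain=1.4:6,samples=90] (\x,{1+2/(\x-1)});
\draw[dashed] plot[domain=-5:0.833,samples=120] (\x,{1+1/(\x-1)});
\draw[dashed] plot[domain=-5:0.666,samples=120] (\x,{1+2/(\x-1)});
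\node at (3.9,3.3) {\small $q=4$};
\node[below] at (-1,-5) {\scriptsize $-1$};
\node[below] at (1,-5) {\scriptsize $1$};
\node[left] at (-5,-1) {\scriptsize $-1$};
\node[left] at (-5,1) {\scriptsize $1$};
\end{tikzpicture}
\caption{Grey points have no FPRAS, apart from those on the dashed hyperbolas $H_1$
and $H_2$. The strips~\eqref{eq:strips} are dark grey. The dark green region is
covered by Corollary~\ref{cor:fpras} and the light green region by~\cite{ALOV}.
White points are not treated here.}
\label{fig:plane}
\end{figure}

The first result starts from the optimisation problem used by Guo and
Zhang~\cite{GZ}. The additional difficulty for general $q$ is that the dominant
terms have unknown signs and might cancel. We isolate a single dominant term and
show, arithmetically, that it is not too small.

For the second result we work with the loop representation of~\cite{BKW}, and build
a flow by exploring one loop. The general plan of revealing coordinates one at a
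time, while controlling the cost of the flow with a quadratic potential, was
suggested by the work on common bases~\cite{OpenAI,CL}. The exploration and the
potential used here are specific to loops, and no log-concavity is involved.

We do not obtain a classification of the whole plane. For $x,y>1$ and $q>4$,
Theorem~\ref{thm:slow} concerns one Markov chain, and we do not know whether some
other algorithm gives an FPRAS. We also leave aside the points with
$-1\leq\min(x,y)<1$ that do not meet the hypotheses of Theorem~\ref{thm:shift}.

\subsection{The multivariate formulation}

For a weight function $w$ on $E$, put $w(A)=\prod_{e\in A}w(e)$ and
\[
Z(G;q,w)=\sum_{A\subseteq E}w(A)\,q^{\kappa(A)-1}.
\]
This is the usual multivariate Tutte polynomial divided by $q$. The normalisation,
with $0^0=1$, lets us treat $q=0$ along with all other values. If $G$ is connected
and all edges have weight $y-1\neq0$, then
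\begin{equation}\label{eq:ZT}
Z(G;q,y-1)=(y-1)^{n-1}\,T(G;x,y).
\end{equation}
Our hardness proof passes through the following problem.
\prob{$\multitutte(q;\alpha_1,\alpha_2)$.}
{A connected planar graph $G=(V,E)$ and weights $w:E\to\{\alpha_1,\alpha_2\}$.}
{$Z(G;q,w)$.}

When $q$ and all weights are positive, the \emph{random-cluster measure} $\mu$ gives
each $A\subseteq E$ a probability proportional to $w(A)q^{\kappa(A)}$. A step of the
\emph{Glauber dynamics} picks an edge $e$ uniformly and resamples its state from
$\mu$, given the states of the other edges. Thus $e$ is included with probability
$w(e)/(1+w(e))$ if its ends are connected in $A\setminus\{e\}$, and with probability
$w(e)/(q+w(e))$ otherwise.

\section{Technical preparation}

\subsection{Implementing edge weights}\label{sec:implement}

We recall the gadget formalism of~\cite{GJplanar}, adjusted to our normalisation.
Let $\Upsilon$ be a connected weighted plane graph with distinct terminals $s$ and
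$t$ on its outer face. Define
\[
Z_{st}(\Upsilon)=\sum_{A:\ s,t\text{ connected}}w(A)q^{\kappa(A)-1},\qquad
Z_{s|t}(\Upsilon)=\sum_{A:\ s,t\text{ not connected}}w(A)q^{\kappa(A)-2}.
\]
If $Z_{s|t}(\Upsilon)\neq0$, then $\Upsilon$ \emph{implements} the weight
$w^*=Z_{st}(\Upsilon)/Z_{s|t}(\Upsilon)$. Suppose that $(G',w')$ arises from $(G,w)$
by substituting $\Upsilon$ for an edge of weight $w^*$. Summing first over the edges
of $\Upsilon$ gives
\begin{equation}\label{eq:subst}
Z(G';q,w')=Z_{s|t}(\Upsilon)\,Z(G;q,w).
\end{equation}
Substitution preserves planarity and connectivity, and implementations can be
composed.

Weights $w_1$ and $w_2$ in parallel implement $(1+w_1)(1+w_2)-1$, with $Z_{s|t}=1$.
In series they implement $w_1w_2/(q+w_1+w_2)$, provided that the denominator is not
zero.

Let $y\neq1$. We say that $(x,y)$ \emph{shifts to} $y^*$ if a gadget with all
weights equal to $y-1$ implements $y^*-1$. The set of such $y^*$ is closed under
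multiplication, by parallel composition. For $x\neq-1$, induction on the series rule
shows that a path of $k$ edges shifts $(x,y)$ to
\begin{equation}\label{eq:stretch}
1+\frac{y-1}{1+x+\dots+x^{k-1}}=
\begin{cases}1+q/(x^k-1),&x\neq1,\\ 1+(y-1)/k,&x=1.\end{cases}
\end{equation}

\subsection{An expansion and a lower bound}

A \emph{connected partition} $\Pi$ of $G$ is a partition of $V$ in which every block
induces a connected subgraph. Let $E(\Pi)$ be the set of edges that lie within
blocks. This set determines $\Pi$, so there are at most $2^m$ connected partitions.
Let $G/\Pi$ be the loopless graph obtained by shrinking each block to a vertex and
discarding $E(\Pi)$. It is connected and planar if $G$ is. Write
$\chi(K)=Z(K;q,-1)$, which is the polynomial $P(K;q)/q$. We use the standard
expansion
\begin{equation}\label{eq:flats}
Z(G;q,w)=\sum_{\Pi}\chi(G/\Pi)\prod_{e\in E(\Pi)}(1+w(e)).
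\end{equation}
To verify it, let $q$ be a positive integer. Then $qZ(G;q,w)$ is the sum, over all
maps $V\to\{1,\dots,q\}$, of the product of $1+w(e)$ over the monochromatic edges.
Grouping the maps by their monochromatic components gives~\eqref{eq:flats}. Both
sides are polynomials in $q$, so the identity holds for all $q$.

\begin{lemma}\label{lem:nonzero}
Suppose that $q\notin\{1,2,3\}$ is rational. There is a rational constant
$\Gamma>1$ such that every connected loopless planar graph $K$ with at most $m$
edges satisfies $\Gamma^{-m}\leq|\chi(K)|\leq\Gamma^m$.
\end{lemma}

\begin{proof}
As a polynomial in $q$, $\chi(K)$ is monic, has integer coefficients, and has degree
$|V(K)|-1\leq m$. Its rational roots are therefore integers. No integer $q\geq4$ is
a root, by the four-colour theorem~\cite{RSST}. No $q\leq0$ is a root, because
$\chi(K)=\pm T(K;1-q,0)$ and $T(K;x,0)$ is a non-zero polynomial with non-negative
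coefficients. So $\chi(K)\neq0$.

If $s$ is the denominator of $q$, then $s^m\chi(K)$ is a non-zero integer, and hence
$|\chi(K)|\geq s^{-m}$. The definition of $Z$ gives
$|\chi(K)|\leq2^m\max(1,|q|)^m$. Take $\Gamma=2s\max(1,|q|)$.
\end{proof}

\section{Proving inapproximability}

\subsection{The starting point}

For $f:E\to\mathbb Z$, write $f(\Pi)=\sum_{e\in E(\Pi)}f(e)$.
\prob{\textsc{Planar Coalition Structure}.}
{A planar graph $G=(V,E)$ and a function $f:E\to\mathbb Z$, given in unary.}
{The maximum of $f(\Pi)$ over the connected partitions $\Pi$ of $G$.}
This problem is NP-hard, by a theorem of Voice, Polukarov and Jennings~\cite{VPJ};
see also~\cite[Theorem~5]{BKKZ} and~\cite[Proposition~10]{GZ}. The maximum is
additive over components, so we may assume that $G$ is connected and $m\geq1$.

We also need the isolation lemma of Mulmuley, Vazirani and Vazirani~\cite{MVV}. It
states that if the elements of an $m$-set receive independent uniform weights from
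$\{1,\dots,R\}$, then any fixed non-empty family of subsets has a unique member of
maximum weight with probability at least $1-m/R$.

\subsection{The main lemma}

\begin{lemma}\label{lem:hard}
Suppose that $q\notin\{1,2\}$, $\alpha_1>0$ and $\alpha_2\in(-1,0)$ are rational.
Unless $\RP=\NP$, no randomised polynomial-time algorithm approximates the absolute
value of the output of $\multitutte(q;\alpha_1,\alpha_2)$ within a factor of $2$
with probability at least $3/4$.
\end{lemma}

\begin{proof}
Assume that there is such an algorithm. We show that $\NP\subseteq\mathrm{BPP}$,
which implies $\RP=\NP$~\cite{Ko}. Put $\lambda=1+\alpha_1>1$ and
$\xi=1+\alpha_2\in(0,1)$. A bundle of $i+j\geq1$ parallel edges implements
$\xi^i\lambda^j-1$, and substituting it does not change $Z$.

If $q=3$, we argue as in~\cite{GJplanar}. Give every edge of a connected planar
graph the weight $\xi^i-1$, where $i=O(n)$ is chosen so that $3^n\xi^i<1/4$. Then
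$3Z\geq1$ if the graph is $3$-colourable, and $0<3Z<1/4$ otherwise. So the algorithm
decides planar $3$-colourability, which is NP-complete~\cite{GJS}.

Now let $q\neq3$, and let $(G,f)$ be an instance of \textsc{Planar Coalition
Structure} with optimum $F$. Choose $r(e)\in\{1,\dots,8m\}$ independently and
uniformly for $e\in E$. Put $f'=10m^2f+r$ and $F'=\max_\Pi f'(\Pi)$. Since
$0\leq r(\Pi)\leq8m^2$, every maximiser of $f'$ maximises $f$, and
$F=\lfloor F'/(10m^2)\rfloor$. Apply the isolation lemma to the sets $E(\Pi)$ with
$f(\Pi)=F$. With probability at least $7/8$, the function $f'$ has a unique
maximiser. Suppose that this happens.

With $\Gamma$ as in Lemma~\ref{lem:nonzero}, let
\[
\Lambda=\lceil2\Gamma\lambda\rceil^m\qquad\text{and}\qquad M=9\Lambda^2.
\]
For each edge $e$, take the least $i\geq1$ with $\xi^i\leq M^{f'(e)}$, and then the
least $j\geq0$ with $\xi^i\lambda^j\geq M^{f'(e)}$. Both are polynomially bounded,
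since $f$ is given in unary. The weight $w(e)=\xi^i\lambda^j-1$ satisfies
\[
M^{f'(e)}\leq1+w(e)\leq\lambda M^{f'(e)}.
\]
By Lemma~\ref{lem:nonzero}, the term of~\eqref{eq:flats} indexed by $\Pi$ has
absolute value between $\Gamma^{-m}M^{f'(\Pi)}$ and $(\Gamma\lambda)^mM^{f'(\Pi)}$.
In particular, the maximiser contributes at least $M^{F'}/\Lambda$ in absolute
value, and all other terms together contribute at most $\Lambda M^{F'-1}$. Thus
\[
\frac{M^{F'}}{2\Lambda}\leq|Z(G;q,w)|\leq\Lambda M^{F'}.
\]
A factor-$2$ approximation to $|Z(G;q,w)|$ therefore lies in
$[M^{F'}/(4\Lambda),\,2\Lambda M^{F'}]$. As $M>8\Lambda^2$, these intervals are
disjoint for distinct integers $F'$. So we recover $F'$, and hence $F$, with overall
probability at least $\frac78\cdot\frac34>\frac12$. Repetition and a majority vote
complete the proof.
\end{proof}

\subsection{The main hardness result}

\begin{theorem}\label{thm:shift}
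Let $(x,y)$ be a rational point with $y\neq1$ and $q\notin\{1,2\}$. Suppose that
$(x,y)$ shifts to some $y_1$ with $|y_1|>1$ and to some $y_2$ with $|y_2|<1$. If
$\RP\neq\NP$, then $\planartutte(x,y)$ has no FPRAS. Indeed, for every fixed
$\delta\in(0,1)$, no randomised polynomial-time algorithm approximates $|T(G;x,y)|$
within a factor of $2^{m^{1-\delta}}$ on planar graphs.
\end{theorem}

\begin{proof}
We may assume that $y_2\neq0$. Otherwise, put the weight $y_2-1=-1$ in series with
the weight $y_1^{2k}-1$. This is a shift to $(q-1)/(q-2+y_1^{2k})$, which is
non-zero and lies in $(-1,1)$ for large $k$.

We can now fix gadgets implementing $\alpha_1=y_1^2-1>0$ and
$\alpha_2=y_2^2-1\in(-1,0)$. Substitute them for the edges of an instance $(G,w)$ of
$\multitutte(q;\alpha_1,\alpha_2)$, obtaining a connected planar graph $G'$.
By~\eqref{eq:ZT} and~\eqref{eq:subst}, $T(G';x,y)$ equals $Z(G;q,w)$ times an easily
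computed non-zero number. So Lemma~\ref{lem:hard} rules out a factor-$2$
approximation to $|T|$.

Finally, gluing $k$ copies of a graph at one vertex raises its Tutte polynomial to
the power~$k$. If the graph has $m$ edges and $k\geq m^{1/\delta}$, then the $k$th
root of a factor-$2^{(km)^{1-\delta}}$ approximation for the glued graph is a
factor-$2$ approximation for the original.
\end{proof}

\begin{corollary}\label{cor:half}
Suppose that $\RP\neq\NP$, and let $(x,y)$ be a rational point with $\min(x,y)<-1$.
If $q\in\{1,2\}$, then $\planartutte(x,y)$ can be solved exactly in polynomial time.
Otherwise the conclusions of Theorem~\ref{thm:shift} hold at $(x,y)$. In particular,
for every rational $q>2$ there is no FPRAS for the chromatic polynomial or the flow
polynomial of a planar graph at~$q$.
\end{corollary}

\begin{proof}
The first claim is due to Vertigan~\cite{Vertigan}. Let $q\notin\{1,2\}$. A plane
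graph and its dual satisfy $T(G;x,y)=T(G^*;y,x)$, so we are free to exchange $x$
and~$y$.

If $q\neq0$, assume that $x<-1$. The values $1+q/(x^k-1)$ in~\eqref{eq:stretch}
converge to $1$ and lie alternately above and below it. They supply both $y_1$
and~$y_2$.

If $q=0$, assume that $x=1$ and $y<-1$. Take $y_1=y$ and $y_2=1+(y-1)/k$ for a
large~$k$.
\end{proof}

\section{The ferromagnetic region $1<q\leq4$}

\subsection{Loop systems}\label{sec:loops}

Fix $\theta\in(1,2]$. A \emph{loop system} consists of a finite set $D$ of
\emph{darts}, a permutation $\sigma$ of $D$, a set $E$ of $m$ pairwise disjoint
two-element subsets of $D$, called \emph{edges}, and a weight $t_e>0$ for each edge.
Let $\tau_e$ be the transposition of the two darts of $e$. For $A\subseteq E$,
define
\[
\pi_A=\sigma\circ\prod_{e\in A}\tau_e,\qquad
\mu(A)\propto\theta^{\ell(A)}\prod_{e\in A}t_e,
\]
where $\ell(A)$ is the number of cycles of $\pi_A$ and $\mu$ is a probability
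measure. Conditioning on the state of an edge $e$ gives the measure of a loop system
with the same darts and $m-1$ edges: remove $e$ from $E$, and replace $\sigma$ by
$\sigma\circ\tau_e$ if $e$ is present.

The planar random-cluster model is of this form~\cite{BKW}. Let $G$ be a plane graph
without isolated vertices. Let $D$ be its set of half-edges, and let $\sigma$ rotate
the half-edges around each vertex. The cycles of $\pi_A$ trace the boundary curves
of a thin neighbourhood of $(V,A)$. Euler's formula, applied to each component,
gives $\ell(A)=2\kappa(A)+|A|-n$. So, with $\theta=\sqrt q$ and $t_e=w(e)/\theta$,
\begin{equation}\label{eq:euler}
w(A)\,q^{\kappa(A)}=\theta^{\,n}\,\theta^{\ell(A)}\prod_{e\in A}t_e .
\end{equation}
We make no further use of planarity in this section.

We need to know what happens when one edge $e=\{d,d'\}$ changes state. For
$B\subseteq E\setminus\{e\}$, write $B^0=B$ and $B^1=B\cup\{e\}$. Let $J_e(A)$ be $1$
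if $d$ and $d'$ lie on the same cycle of $\pi_A$, and $0$ otherwise. The
permutations $\pi_{B^0}$ and $\pi_{B^1}$ differ by exchanging the images of $d$ and
$d'$. Hence one of them, the \emph{split} state, has two cycles
\[
(d,u_1,\dots,u_r)\quad\text{and}\quad(d',v_1,\dots,v_s),
\]
and the other, the \emph{joined} state, has in their place the single cycle
\begin{equation}\label{eq:joined}
(d,v_1,\dots,v_s,d',u_1,\dots,u_r).
\end{equation}
All other cycles are common to both. In particular, $\ell+J_e$ takes the same value
at $B^0$ and $B^1$. So there is a number $U_e(B)>0$ such that
\begin{equation}\label{eq:switch}
\mu(B^j)\,\theta^{J_e(B^j)}=t_e^{\,j}\,U_e(B)\qquad\text{for }j\in\{0,1\}.
\end{equation}

Expectations, variances and covariances are taken under $\mu$ unless another measure
is indicated. For a real function $g$ on the subsets of $E$, let $\Ex_eg$ be its
conditional expectation given the states of all edges other than $e$. Put
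\begin{equation}\label{eq:dirichlet}
\Dir_e(g)=\Ex\big[(g-\Ex_eg)^2\big]
=\sum_{B\subseteq E\setminus\{e\}}
\frac{\mu(B^0)\mu(B^1)}{\mu(B^0)+\mu(B^1)}\,\big(g(B^1)-g(B^0)\big)^2
\end{equation}
and $\Dir(g)=\sum_{e\in E}\Dir_e(g)$. The Dirichlet form of the Glauber dynamics is
$\Dir(g)/m$.

\subsection{A covariance bound}

\begin{lemma}\label{lem:cov}
Consider a loop system with $m$ edges and $\theta\in(1,2]$. Let $o$ and $z$ be
distinct darts, and let $X(A)$ be the indicator that they lie on the same cycle of
$\pi_A$. Then every function $g$ satisfies
\[
\Cov(g,\theta^X)^2\leq8m\,\Dir(g).
\]
\end{lemma}

\begin{proof}
Let $p=\Ex X$. We will construct functions $\Delta_e$, for $e\in E$, such that
\begin{gather}
X-p=-\sum_{e\in E}\Delta_e,\qquad \Ex_e\Delta_e=0\ \text{ for every }e,
\label{eq:decomp}\\
\sum_{e\in E}\Ex\big[\Delta_e^2\big]\leq\frac{8m}{(\theta-1)^2}.\label{eq:energy}
\end{gather}
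This suffices. Indeed, \eqref{eq:decomp} gives
$\Cov(g,X)=-\sum_e\Ex[(g-\Ex_eg)\Delta_e]$. By Cauchy--Schwarz and~\eqref{eq:energy},
the square of this is at most $8m\Dir(g)/(\theta-1)^2$. The lemma follows because
$\theta^X=1+(\theta-1)X$.

\medskip\noindent\textbf{Step 1: The exploration.}
Draw $A$ from $\mu$, and let $C=C(A)$ be the cycle of $\pi_A$ through $o$. We follow
$C$ from $o$, looking at the state of an edge only when it is needed. The process
maintains a path of darts, initially just $o$. When the last dart of the path is
$d$, it makes one of two moves.
\begin{itemize}
\item If $d$ belongs to an edge $e=\{d,d'\}$ that has not been revealed, then it
\emph{reveals} whether $e\in A$.
\item Otherwise $\pi_A(d)$ is known. The process ends if $\pi_A(d)=o$, and appends
$\pi_A(d)$ to the path if not.
\end{itemize}
In a revealing move $d'$ is not on the path, since otherwise $e$ would have been
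revealed earlier. The sets $A$ that produce a given history are exactly those that
agree with it on the revealed edges.

The process also maintains a \emph{charge} $h:D\to\mathbb R$, which is determined by
the history. Initially $h(z)=1$, $h(o)=-p$, and all other charges are zero. Let
$H(A)$ be the total current charge on $C(A)$, so that initially $H=X-p$. We will
preserve the invariant
\begin{equation}\label{eq:invariant}
\Ex[H\mid\text{history}]=0.
\end{equation}

Charges change only in revealing moves. Consider such a move, and let $\mathcal B$
be the collection of sets $B\subseteq E\setminus\{e\}$ that agree with the history
before it. Using the charges before the move, define
\[
\eta=-\frac{\sum_{B\in\mathcal B}\mu(B^0)H(B^0)}{\sum_{B\in\mathcal B}U_e(B)},
\qquad\beta_0=\eta,\qquad\beta_1=-\eta/t_e.
\]
If $e$ turns out to have state $j\in\{0,1\}$, then
\[
\text{add $\beta_j$ to $h(d)$ and add $(\theta-1)\beta_j$ to $h(d')$.}
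\]
The dart $d$ lies on $C$, and $d'$ lies on $C$ exactly when $J_e=1$. So this adds
$\beta_j\theta^{J_e}$ to $H$. By~\eqref{eq:switch},
\begin{equation}\label{eq:mass}
\mu(B^j)\,\beta_j\,\theta^{J_e(B^j)}=(-1)^j\,\eta\,U_e(B)
\qquad\text{for }B\in\mathcal B.
\end{equation}
The choice of $\eta$ makes $\sum_{B\in\mathcal B}\mu(B^0)H(B^0)$ vanish after the
update. The corresponding sum over both states was zero before the update, and
by~\eqref{eq:mass} it is unchanged. So the sum for state $1$ vanishes too,
and~\eqref{eq:invariant} is preserved.

Let $\Delta_e(A)$ be the amount $\beta_j\theta^{J_e(A)}$ added to $H(A)$ when $e$ is
revealed in the run on $A$, or $0$ if that run never reveals $e$. The runs on $B^0$
and $B^1$ coincide until $e$ is revealed, so~\eqref{eq:mass} gives
$\Ex_e\Delta_e=0$. When the process ends, the history determines $C$ and hence $H$.
By~\eqref{eq:invariant}, the final value of $H$ is zero. That value is also
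$X-p+\sum_e\Delta_e$, which proves~\eqref{eq:decomp}.

\medskip\noindent\textbf{Step 2: A potential.}
Fix a dart $k\neq o$ that belongs to an edge, say $e(k)$. Let $I_k$ be the indicator
that the run contains a revealing move with $d'=k$. We will show that
\begin{equation}\label{eq:perdart}
\Ex\big[I_k\,\Delta_{e(k)}^2\big]\leq\frac{\theta^2}{(\theta-1)^2}.
\end{equation}
Every revealing move has $d'=k$ for exactly one such $k$. There are at most $2m$
choices of $k$, and $\theta\leq2$, so~\eqref{eq:energy} will follow.

Given $A$ and the current charges, define numbers $a$, $b$ and $\rho$ as follows.
\begin{itemize}
\item If $k\in C$, list $C$ in order, starting from $o$. Let $b$ be the total charge
strictly before $k$, let $a$ be the total charge from $k$ to the end of the list,
and let $\rho=1$.
\item If $k\notin C$, let $b$ be the total charge on $C$, let $a$ be the total charge
on the cycle through $k$, and let $\rho=1/\theta$.
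\end{itemize}
The potential is
\[
\Phi=\rho\,Q(a,b),\qquad\text{where}\quad Q(a,b)=(2-\theta)a^2-2(\theta-1)ab.
\]
The form $Q$ is chosen for the following identity, which is checked by expanding:
\begin{equation}\label{eq:Q}
Q\big(a+(\theta-1)\beta,\;b+\beta\big)-Q(a,b)
=-2(\theta-1)^2\beta\,(a+b)-\theta(\theta-1)^2\beta^2.
\end{equation}
We watch $\Phi$ until $k$ is appended to the path or the process ends, whichever
happens first. Write $\Phi_{\mathrm{start}}$ and $\Phi_{\mathrm{stop}}$ for its first
and last values.

At the start, the charge at $o$ is counted in $b$. So either $a=0$, or $a=1$ and
$b=-p$. Therefore
\begin{equation}\label{eq:start}
\Phi_{\mathrm{start}}\leq(2-\theta)+2(\theta-1)p\leq\theta.
\end{equation}
Suppose that we stop because $k$ has been appended. Then $\rho=1$, the history
determines $b$, and $H=a+b$. By~\eqref{eq:invariant}, the conditional mean of $a$ is
$-b$, so
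\[
\Ex[\Phi\mid\text{history}]
=(2-\theta)\,\Ex[a^2\mid\text{history}]+2(\theta-1)b^2\geq0.
\]
Suppose instead that the process ends without reaching $k$. Then $b=H=0$, so
$\Phi=(2-\theta)a^2/\theta\geq0$. This is the point at which $\theta\leq2$ is
essential. We conclude that
\begin{equation}\label{eq:stop}
\Ex\,\Phi_{\mathrm{stop}}\geq0.
\end{equation}

\medskip\noindent\textbf{Step 3: The effect of one move.}
For fixed $A$, the potential changes only when the charges do. Consider a revealing
move made before we stop, so that $k$ is not on the path. Use the notation of
Step~1, and fix $B\in\mathcal B$. Let $\delta_j$ be the change in $\Phi$ caused by
this move when $A=B^j$. We compute $\mu(B^0)\delta_0+\mu(B^1)\delta_1$.

Let $C'$ and $L$ be the cycles through $d$ and $d'$, respectively, in the split
state. The cycle $C'$ begins with the current path. By~\eqref{eq:joined}, the joined
state is obtained by inserting the darts of $L$ into $C'$ immediately after $d$,
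with $d'$ coming last.

\smallskip\noindent\emph{Case 1: $k\notin L$.}
Either $k$ lies on $C'$ after $d$, or it lies on a third cycle. In either event $a$
and $\rho$ are the same for $B^0$ and $B^1$. The new charges leave $a$ alone and add
$\beta_j\theta^{J_e(B^j)}$ to $b$. Hence
\[
\delta_j=-2(\theta-1)\,\rho\,a\,\beta_j\theta^{J_e(B^j)},
\]
and $\mu(B^0)\delta_0+\mu(B^1)\delta_1=0$ by~\eqref{eq:mass}.

\smallskip\noindent\emph{Case 2: $k\in L$.}
Now $\rho=\theta^{J_e(B^j)-1}$. In both states the charge at $d$ is counted in $b$
and the charge at $d'$ is counted in $a$. Also, in both states the value of $a+b$
before the move is the total charge on $C'\cup L$. Call it $W$. By~\eqref{eq:Q},
\[
\delta_j=-\frac{2(\theta-1)^2W}{\theta}\,\beta_j\theta^{J_e(B^j)}
-(\theta-1)^2\beta_j^2\,\theta^{J_e(B^j)}.
\]
When we multiply by $\mu(B^j)$ and sum over $j$, the first terms cancel
by~\eqref{eq:mass}. Since $\beta_j^2\theta^{J_e(B^j)}\geq\Delta_e(B^j)^2/\theta$, we
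are left with
\[
\sum_{j=0}^1\mu(B^j)\delta_j\leq
-\frac{(\theta-1)^2}{\theta}\sum_{j=0}^1\mu(B^j)\,\Delta_e(B^j)^2.
\]

In neither case is the contribution positive. A revealing move with $d'=k$ can only
occur before we stop, and for such a move every $B\in\mathcal B$ falls under Case~2.
Sum over $B$, and over all histories that lead to a revealing move before we stop.
This gives
\[
\Ex\,\Phi_{\mathrm{stop}}-\Ex\,\Phi_{\mathrm{start}}
\leq-\frac{(\theta-1)^2}{\theta}\,\Ex\big[I_k\,\Delta_{e(k)}^2\big].
\]
Together with~\eqref{eq:start} and~\eqref{eq:stop}, this proves~\eqref{eq:perdart}.
\end{proof}

\subsection{From covariances to the spectral gap}

\begin{lemma}\label{lem:poincare}
In a loop system with $m$ edges and $\theta\in(1,2]$, every function $g$ satisfies
$\Var(g)\leq(4m^2-2m)\,\Dir(g)$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Fix an edge $e$. For
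$j\in\{0,1\}$, let $p_j$ be the probability that $e$ has state $j$, and put
\[
\mu_j(B)=\mu(B^j)/p_j,\qquad g_j(B)=g(B^j),\qquad X_j(B)=J_e(B^j).
\]
Then $\mu_j$ is the measure of a loop system with $m-1$ edges. In that system, $X_j$
is the indicator that two given darts share a cycle. Let $\Dir^j$ be the value of
the form $\Dir$ of that system at $g_j$. We have
\begin{align}
\Dir(g)&=p_0\Dir^0+p_1\Dir^1+\Dir_e(g),\label{eq:dirsplit}\\
\Var(g)&=p_0\Var_{\mu_0}(g_0)+p_1\Var_{\mu_1}(g_1)
+p_0p_1\big(\Ex_{\mu_1}g_1-\Ex_{\mu_0}g_0\big)^2.\label{eq:varsplit}
\end{align}

To bound the last term, we pass through the probability measure $\nu$ that is
proportional to $U_e$. By~\eqref{eq:switch}, for both values of $j$,
\[
\nu(B)=\frac{\mu_j(B)\,\theta^{X_j(B)}}{\Ex_{\mu_j}\theta^{X_j}}.
\]
The denominator is at least $1$, so Lemma~\ref{lem:cov} gives
\[
|\Ex_\nu g_j-\Ex_{\mu_j}g_j|\leq\big|\Cov_{\mu_j}(g_j,\theta^{X_j})\big|
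\leq\sqrt{8(m-1)\Dir^j}.
\]
The formula for $\nu$ also shows that $\mu(B^j)\geq p_j\nu(B)/2$. The function
$uv/(u+v)$ is increasing in each positive variable, so~\eqref{eq:dirichlet} gives
\[
\Dir_e(g)\geq\tfrac12p_0p_1\,\Ex_\nu\big[(g_1-g_0)^2\big]
\geq\tfrac12p_0p_1\,(\Ex_\nu g_1-\Ex_\nu g_0)^2.
\]
By the triangle inequality,
\[
\sqrt{p_0p_1}\,\big|\Ex_{\mu_1}g_1-\Ex_{\mu_0}g_0\big|
\leq\sqrt{8(m-1)p_1}\sqrt{p_0\Dir^0}+\sqrt{8(m-1)p_0}\sqrt{p_1\Dir^1}
+\sqrt{2\Dir_e(g)}.
\]
By Cauchy--Schwarz and~\eqref{eq:dirsplit}, the square of the right-hand side is at
most $(8m-6)\Dir(g)$. By induction, the first two terms of~\eqref{eq:varsplit} sum
to at most $\big(4(m-1)^2-2(m-1)\big)\Dir(g)$. The two coefficients add up to
$4m^2-2m$.
\end{proof}

\subsection{The approximation scheme}

\begin{theorem}\label{thm:gap}
Let $1<q\leq4$. On every planar graph with $m\geq1$ edges and arbitrary positive
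edge weights, the random-cluster Glauber dynamics has spectral gap at least
$1/(4m^3)$.
\end{theorem}

\begin{proof}
Isolated vertices do not affect the measure, so we discard them.
By~\eqref{eq:euler}, the measure is that of a loop system with
$\theta=\sqrt q\in(1,2]$. The spectral gap is the minimum of $\Dir(g)/(m\Var(g))$
over non-constant $g$. Apply Lemma~\ref{lem:poincare}.
\end{proof}

\begin{corollary}\label{cor:fpras}
If $x,y>1$ are rational and $1<q\leq4$, then there is an FPRAS for
$\planartutte(x,y)$.
\end{corollary}

\begin{proof}
Give every edge the weight $y-1$. It is enough to approximate $Z(G;q,y-1)$, which is
an easily computed positive multiple of $T(G;x,y)$. The transition operator of the
dynamics is the average of the orthogonal projections $\Ex_e$, so it has no negative
eigenvalues. Every state has probability at least $e^{-O(m)}$. By
Theorem~\ref{thm:gap} and the usual spectral bound~\cite[Chapter~12]{LP}, the chain
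is within total variation distance $\delta$ of $\mu$ after
$O(m^3(m+\log\delta^{-1}))$ steps.

The rest is the standard reduction from counting to sampling. Let $G_i$ be the
spanning subgraph of $G$ with the first $i$ edges $e_1,\dots,e_i$. Each $G_i$ is
planar, and $Z(G_0;q,y-1)=q^{n-1}$. The ratio $Z(G_{i-1};q,y-1)/Z(G_i;q,y-1)$ is the
probability that $e_i$ is absent under the random-cluster measure on $G_i$. This is
at least $1/y$, because $q\geq1$. So polynomially many samples estimate the ratio
within a factor of $e^{\varepsilon/m}$, with failure probability at most $1/(4m)$.
Dividing $q^{n-1}$ by the product of the $m$ estimates gives the required
approximation.
\end{proof}

\section{Slow mixing for $q>4$}

We finish by showing that the range of $q$ in Theorem~\ref{thm:gap} cannot be
extended upwards. Fix $q>4$. Let $\phi^0$ and $\phi^1$ be the free and wired
random-cluster measures on $\mathbb Z^2$ at the critical edge weight $\sqrt q$.
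Distances and diameters are measured in the $\ell^\infty$ norm. Duminil-Copin,
Gagnebin, Harel, Manolescu and Tassion~\cite[Theorem~1.2 and the remark after
it]{DGHMT} proved that $\phi^0\neq\phi^1$, and that there are constants $c,c'>0$
such that, for all $r\geq1$,
\begin{equation}\label{eq:decay}
\phi^0(\text{the origin is connected to a vertex at distance }r)\leq c'e^{-cr}.
\end{equation}

We also use the following standard facts, valid for
$q\geq1$~\cite[Chapters~3 and~4]{Grimmett}. The random-cluster measure of a finite
graph satisfies the FKG inequality. At weight $\sqrt q$, the measure of any finite
subgraph of $\mathbb Z^2$ is stochastically dominated by $\phi^0$. The measure of a
square grid whose boundary vertices have been identified dominates $\phi^1$ on the
edges of the grid. Finally, $\phi^0$ and $\phi^1$ are invariant under the lattice
symmetries, and $\phi^1$ dominates $\phi^0$. As these two measures differ, their edge
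densities satisfy $\rho_0<\rho_1$.

\begin{theorem}\label{thm:slow}
Let $x,y>1$ and $q>4$. There are planar graphs, with $m$ arbitrarily large, on which
the random-cluster Glauber dynamics with all weights equal to $y-1$ has spectral gap
at most $\exp(-m^{1/13})$.
\end{theorem}

\begin{proof}
We first find a bottleneck in a slightly supercritical grid, and then implement the
edge weight of that grid. Let $r$ be a large integer, let $N=r^4$, and let $G$ be
the $N\times N$ grid, which has $m_0=2N(N-1)$ edges. Let $s$ be any number in
$[r^{-3},2r^{-3}]$. For $0\leq u\leq s$, let $\mu_u$ and $Z_u$ be the random-cluster
measure and partition function of $G$ at edge weight $\sqrt q\,e^u$. Let $S$ be the
decreasing event that every component has diameter at most $2r$. Write $Z_u(S)$ for
its contribution to $Z_u$.

Let $v$ be a vertex, and let $F$ be an increasing event that depends only on edges
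of $G$ with both ends within distance $r$ of $v$. We claim that
\begin{equation}\label{eq:local}
\mu_u(F\mid S)\leq(1+O(1/r))\,\phi^0(F).
\end{equation}
Condition on $S$, and on all components that contain a vertex at distance more than
$3r$ from $v$. None of these components comes within distance $r$ of $v$. The
remaining vertices induce a subgraph $K$ with $O(r^2)$ edges. The conditional law on
$K$ is its own random-cluster measure, conditioned on a decreasing event. By FKG,
dropping this last conditioning does not decrease the probability of $F$. Changing
the edge weight on $K$ to $\sqrt q$ then alters probabilities by a factor of at most
$e^{O(sr^2)}=1+O(1/r)$. The resulting measure is dominated by $\phi^0$, which
proves~\eqref{eq:local}.

Next we show that $S$ is unlikely under $\mu_s$. Applying~\eqref{eq:local} to single
edges gives
\[
\frac{d}{du}\log Z_u(S)=\Ex_{\mu_u}\big[\,|A|\bigm|S\,\big]\leq(\rho_0+o(1))\,m_0,
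\]
so $Z_s(S)\leq Z_0\exp\big((\rho_0+o(1))sm_0\big)$. Let $Z'_u$ be the partition
function after the boundary vertices of $G$ are identified. Then
$Z'_u\leq Z_u\leq q^{4N}Z'_u$. Jensen's inequality and the comparison with $\phi^1$
give $Z'_s\geq Z'_0\exp(\rho_1sm_0)$. Hence
\[
\mu_s(S)=\frac{Z_s(S)}{Z_s}\leq q^{4N}\exp\big(-(\rho_1-\rho_0-o(1))\,sm_0\big).
\]
Since $sm_0\geq r^5$ and $N=r^4$, we have $\mu_s(S)\leq1/2$ for large $r$.

On the other hand, $S$ is hard to leave. Let $\partial S$ consist of the members of
$S$ that can leave $S$ through a change to one edge. Each of them has a component of
diameter at least $r$. Apply~\eqref{eq:local} to the event that $v$ is connected to
a vertex at distance $r$, use~\eqref{eq:decay}, and sum over $v$. For large $r$ this
gives
\begin{equation}\label{eq:bottleneck}
\mu_s(\partial S\mid S)\leq2c'N^2e^{-cr}.
\end{equation}

It remains to implement a suitable weight. Let $k=\lceil4\log r/\log x\rceil$.
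By~\eqref{eq:stretch}, a path of $k$ edges shifts $(x,y)$ to a value $y^*>1$ with
$\log y^*=\Theta(r^{-4})$. As $s$ ranges over $[r^{-3},2r^{-3}]$, the quantity
$\log(1+\sqrt q\,e^s)$ ranges over an interval of length $\Theta(r^{-3})$. So some
$O(r^4)$ parallel copies of the path implement $\sqrt q\,e^s$ for some $s$ in this
range. Substitute this gadget for every edge of $G$. The resulting planar graph $G'$
has $m=O(r^{12}\log r)$ edges, all of weight $y-1$.

Map each edge set of $G'$ to the set of edges of $G$ whose gadgets connect their
terminals internally. The summation behind~\eqref{eq:subst} shows that this map
carries the random-cluster measure of $G'$ to $\mu_s$. One step of the dynamics on
$G'$ changes the image in at most one edge. So the preimage of $S$ has probability
at most $1/2$, and its conductance is at most $\mu_s(\partial S\mid S)$. The spectral
gap is at most twice this conductance~\cite[Chapter~13]{LP}.
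By~\eqref{eq:bottleneck}, it is at most $4c'r^8e^{-cr}$, which is less than
$\exp(-m^{1/13})$ for large $r$.
\end{proof}

\end{document}
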